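\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{conj}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cc}{\mathcal C}
\newcommand{\ch}{\mathcal H}
\newcommand{\ct}{\mathcal T}
\newcommand{\ce}{\mathcal E}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\KO}{\widetilde{KO}}
\newcommand{\eps}{\varepsilon}

\title{$\cc^0$-flexibility of Lagrangian submanifolds\\ and local knots in the cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a symplectic homeomorphism of a closed manifold that takes a Lagrangian torus to a smooth Lagrangian torus, although no symplectic diffeomorphism does so. The construction rests on the existence of an invertible, nontrivial Lagrangian knot in $\R^{3470}$. This knot disproves a conjecture of Membrez and Opshtein, and the nearby Lagrangian conjecture for a sphere and for tori. On the rigid side, symplectic homeomorphisms preserve the symplectomorphism type of the cotangent bundle of a closed Lagrangian.
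\end{abstract}

\section{Introduction}

Our main result is that $\cc^0$-rigidity, which holds for the classical invariants of a closed Lagrangian submanifold, fails for the submanifold itself. A homeomorphism between symplectic manifolds is called \emph{symplectic} when it is a limit of symplectic diffeomorphisms, uniformly on compact sets. The action of such maps on submanifolds was studied in \cite{BO}. For Lagrangians, the basic problem is the following \cite[Question 1 and Proposition 6]{MO}.

\begin{question}
Suppose that a symplectic homeomorphism $h:M\to M'$ takes a closed Lagrangian $L$ onto a smooth submanifold $L'$. Does some symplectic diffeomorphism $M\to M'$ take $L$ to $L'$?
\end{question}

The known results point to a positive answer. The submanifold $L'$ is Lagrangian \cite{LS94,HLS}. The main theorem of Membrez and Opshtein \cite{MO} says that $h$ preserves the area homomorphism and the Maslov class. Further results on Liouville classes appear in \cite{ACLS}, and on higher Maslov data, in the Legendrian setting, in \cite{AIKL}. Membrez and Opshtein also showed that the answer is yes if the following weak form of the nearby Lagrangian conjecture holds for $Q=L$.

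\begin{conj}[{\cite[Conjecture 5]{MO}}]
A closed exact Lagrangian in $T^*Q$ is Hamiltonian isotopic to the zero section as soon as one of its Weinstein neighbourhoods contains the zero section.
\end{conj}

We show that the answer is no.

\begin{thm}\label{thm:main}
For every $d\ge1735$ there are a closed K\"ahler manifold $M$ of real dimension $2d$, Lagrangian tori $L,L'\subset M$ and a symplectic homeomorphism $h$ of $M$ such that
\begin{itemize}
\item[a)] $h(L)=L'$,
\item[b)] no symplectic diffeomorphism of $M$ takes $L$ to $L'$.
\end{itemize}
The map $h$ is bi-Lipschitz and is a uniform limit of Hamiltonian diffeomorphisms. For $d=1735$ it is supported in a Darboux ball and smooth away from one point.
\end{thm}

The list of rigid invariants in \cite{MO} can nevertheless be extended, in all dimensions.

\begin{thm}\label{thm:cotangent}
If a symplectic homeomorphism takes a closed Lagrangian $L$ onto a smooth submanifold $L'$, then $T^*L$ and $T^*L'$ are symplectomorphic.
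\end{thm}

The nearby Lagrangian conjecture was recently disproved in a preprint of OpenAI \cite{OAI}, for $Q=S^9\times S^{N-1}$ with $N$ large. That example is spread along the factor $S^{N-1}$. To obtain a homeomorphism we need knotting at arbitrarily small scales, and we get it from a local example.

A \emph{knot} is the image of a Lagrangian embedding $\R^n\to\R^{2n}=T^*\R^n$ that equals the zero section outside a compact set. It is \emph{trivial} if a compactly supported Hamiltonian isotopy takes it to $\R^n$. For $n=2$ all knots are trivial \cite{EP}. We write $K\#K'$ for the result of placing two knots side by side, and $Q\#K\subset T^*Q$ for the result of inserting $K$ into the zero section by a chart of $Q$. The \emph{mirror} $\bar K$ is the image of $K$ under $(x_n,\xi_n)\mapsto(-x_n,-\xi_n)$.

\begin{thm}\label{thm:knot}
For $n=1735$ there is a knot $K\subset\R^{2n}$ such that, for all $k\ge0$,
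\begin{itemize}
\item[a)] $K\#\bar K$ is trivial,
\item[b)] for $Q=S^n$ and $Q=\T^n$, the Lagrangian $(Q\#K)\times\T^k\subset T^*(Q\times\T^k)$ is not Hamiltonian isotopic to the zero section,
\item[c)] $(\T^n\#K)\times\T^k$ is not Hamiltonian isotopic to $(\T^n\#\bar K)\times\T^k$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:conj}
The conjecture above, and hence the nearby Lagrangian conjecture, is false for $Q=S^{1735}$ and for $Q=\T^d$, $d\ge1735$.
\end{cor}

The obstruction in theorem \ref{thm:knot} comes from Waldhausen's tube spaces \cite{Wa}, which were related to generating functions in \cite{Kr,ACGK,AACK,AIS}. We take two ideas from \cite{OAI}. One is to realise a family of tubes by a Lagrangian, using a linear coupling to a sphere and a rescaling that separates the branches. The other is the form of the obstruction, proposition \ref{prop:gf}. We prove what we need of both, and no statement of \cite{OAI} is assumed.

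The new step is the localisation. We replace the round sphere of \cite{OAI} by an \emph{exotic} sphere, embedded in $\R^n$ so as to represent the stable homotopy class $\beta_1$. This multiplies the obstruction by $\beta_1$, and we exhibit a class that survives the multiplication.

Some questions stay open. The dimension $1735$ is surely not optimal, and we have no example with $M=\R^{2d}$. We also do not know whether $L$ and $L'$ must always be diffeomorphic.

\medskip\noindent\textbf{Organisation of the paper.} In \S\ref{sec:swindle} we turn an invertible knot into a symplectic homeomorphism. Theorem \ref{thm:knot} is proved in \S\ref{sec:knot}, and theorems \ref{thm:main} and \ref{thm:cotangent} in \S\ref{sec:c0}. Corollary \ref{cor:conj} is derived in \S\ref{sec:nlc}. The appendix contains the two facts on generating functions that we use.

\medskip\noindent\textbf{Notation.}
\begin{itemize}
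\item We fix the regular prime $p=29$ and put
\[ j=4p-3=113,\quad m=2p^2-2p-2=1622,\quad n=j+m=1735,\quad N=346.\]
\item Points of a cotangent bundle are written $(x,\xi)$, and $\lambda$ is the Liouville form.
\item $q_{a,c}$ is the standard quadratic form with $a$ negative and $c$ positive squares. The signature $(a,c)$ is \emph{large} if $a$ is large compared with $n$, and $c$ is large compared with $a$.
\item $G(l)$ is the space of self-homotopy equivalences of $S^{l-1}$. Its group $\pi_i$ is the stable stem $\pi_i^s$ for $0<i<l-2$.
\end{itemize}

\section{A source of symplectic homeomorphisms}\label{sec:swindle}

This section explains why theorem \ref{thm:knot} is relevant to $\cc^0$-geometry. The argument is Mazur's infinite swindle \cite{Ma}.

Let $U\subset\R^{2n}$ be an open ball centred on $\R^n$. Knots are simply connected and $\R^n\setminus U$ is connected. So an isotopy of knots that is stationary outside a compact subset of $U$ is induced by a Hamiltonian supported in $U$. In particular, knots can be rescaled and moved along $\R^n$ inside $U$ by such Hamiltonians, and $\#$ is commutative up to isotopy.

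\begin{prop}\label{prop:swindle}
Let $K,K'$ be knots with $K\#K'$ trivial. Then there is a bi-Lipschitz homeomorphism $h$ of $\R^{2n}$, smooth away from $0$, such that $h(\R^n)$ is a rescaled translate of $K$. It is a uniform limit of Hamiltonian diffeomorphisms supported in a fixed ball.
\end{prop}

\begin{proof}
We may assume that $K$ and $K'$ agree with $\R^n$ outside the unit ball. Let $e_1\in\R^n$ be the first basis vector. For $l\ge0$ let $B_l$ be the ball with centre $2^{-l}e_1$ and radius $2^{-l}/100$, and $U_l$ the ball with centre $\frac34 2^{-l}e_1$ and radius $2^{-l}/3$. Then $U_l$ contains $B_l$ and $B_{l+1}$ and meets no other $B_i$. The $U_l$ with $l$ of a given parity are disjoint. Let $K_l$ be the copy in $B_l$ of $K$ if $l$ is even, and of $K'$ if $l$ is odd.

Shrink a trivialisation of $K\#K'$ and then move the two summands into place. This gives Hamiltonian diffeomorphisms $\psi_0,\psi_1$, generated in $U_0,U_1$ respectively, with $\psi_l(\R^n)=K_l\#K_{l+1}$. Define $\psi_{l+2}(z)=\frac14\psi_l(4z)$. The same properties then hold for all $l$. Put
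\[ h_0=\prod_{l\text{ even}}\psi_l,\qquad h_1=\prod_{l\text{ odd}}\psi_l .\]
In each product the supports are disjoint and shrink to $0$, and the derivatives of the $\psi_l^{\pm1}$ are uniformly bounded. So $h_0$ and $h_1$ are bi-Lipschitz, fix $0$, are smooth elsewhere, and are uniform limits of their partial products. Both $h_0(\R^n)$ and $h_1(K_0)$ equal the set obtained from $\R^n$ by inserting all the $K_l$. Hence $h=h_1^{-1}h_0$ takes $\R^n$ to $K_0$.
\end{proof}

\section{Local Lagrangian knots}\label{sec:knot}

The scheme of proof of theorem \ref{thm:knot} is as follows. The behaviour at infinity of a generating function defines a family of tubes, whose class obstructs Hamiltonian isotopy to the zero section (\S\ref{sec:gf}). Families of $h$-cobordisms give families of tubes (\S\ref{sec:hcob}). We select such a family $\theta$ over $S^j$ with $\theta\beta_1\ne0$ (\S\ref{sec:theta}), and a homotopy sphere $P\subset\R^n$ that represents $\beta_1$ (\S\ref{sec:sphere}). We then build a knot near $P$ (\S\ref{sec:construction}), whose obstruction is $\theta\beta_1$ (\S\ref{sec:proofknot}).

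\subsection{Tubes and generating functions}\label{sec:gf}

Consider $\cc^1$ functions on $\R^{a+c}$ that are positively homogeneous of degree $2$ and have no critical point other than $0$. The last condition means that $0$ is a regular value on the unit sphere. Let $\ct_{a,c}$ be the path component of $q_{a,c}$ in this space, for the $\cc^1$-topology on the sphere. Its elements are called \emph{tube functions}. A \emph{tube} is a domain in $S^{a+c-1}$ isotopic to
\[ \Delta=\{q_{a,c}\le0\}\cap S^{a+c-1}\cong S^{a-1}\times D^c. \]
Tube functions can be smoothed on the sphere, and the functions that define a given tube form a convex set. So $g\mapsto\{g\le0\}$ identifies $\ct_{a,c}$ with the space of tubes, up to weak equivalence. We pass freely between the two.

Let $Q$ be a closed connected manifold. Let $\ct(Q)$ be the set of continuous families $(g_x)_{x\in Q}$ of tube functions, modulo homotopy and direct sum with constant nondegenerate quadratic forms. Direct sum makes $\ct(Q)$ a commutative monoid, contravariant in $Q$. A subbundle $E\subset Q\times\R^k$ gives a family of quadratic forms $q_E$, equal to $-|\cdot|^2$ on $E$ and $|\cdot|^2$ on $E^\perp$. This defines a natural homomorphism $r:\KO(Q)\to\ct(Q)$. The classes in its image are called \emph{rigid}.

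A smooth function $F(x,w)$ on $Q\times\R^k$ \emph{generates} a Lagrangian $\Lambda\subset T^*Q$ if $0$ is a regular value of $\nabla_wF$ and $(x,w)\mapsto(x,\partial_xF)$ is a diffeomorphism from $\{\nabla_wF=0\}$ onto $\Lambda$. We call $F$ \emph{tame} if there are a family of tube functions $g_x$ and a constant $C$ with
\[ |\nabla_wF(x,w)-\nabla g_x(w)|\le C,\qquad |\partial_xF(x,w)|\le C(1+|w|^2). \]
We call $g$ the \emph{principal part} of $F$, and write $[F]\in\ct(Q)$ for its class. The next statement is proved in the appendix.

\begin{prop}\label{prop:gf}
Let a tame function $F$ generate $\Lambda\subset T^*Q$.
\begin{itemize}
\item[a)] Every Lagrangian that is Hamiltonian isotopic to $\Lambda$ is generated by a tame function $F'$ with $[F']=[F]$.
\item[b)] If $\dim Q=n$ and $\Lambda$ is the zero section, then $[F]$ is rigid.
\end{itemize}
\end{prop}

For $Q=S^n$ or $\T^n$, let $\nu:Q\to S^n$ collapse the complement of a small ball.

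\begin{lemma}\label{le:torus}
Let $g:S^n\to\ct_{a,c}$ be a based map. If $g\circ\nu$ is rigid, then $g\oplus q$ is null-homotopic for some constant form $q$.
\end{lemma}

\begin{proof}
Since $n\equiv7\pmod 8$, we have $\KO(S^n)=0$. This settles the case $Q=S^n$.

Let $Q=\T^n$ and $[g\circ\nu]=r(E)$. For $I\subset\{1,\dots,n\}$, let $e_I:\T^n\to\T^n$ set the coordinates in $I$ to zero. The class $\sum_I(-1)^{|I|}e_I^*E$ vanishes on every coordinate subtorus of dimension $n-1$. By the stable splitting of $\T^n$ it is pulled back from $S^n$, so it is zero. For $I\ne\emptyset$ the map $\nu\circ e_I$ is null-homotopic, so $r(e_I^*E)=0$. Hence $r(E)=0$, that is, $(g\oplus q)\circ\nu$ is null-homotopic for some $q$.

The attaching map of the top cell of $\T^n$ has null-homotopic suspension. By the Puppe sequence, $g\oplus q$ is null-homotopic.
\end{proof}

\subsection{From $h$-cobordisms to tubes}\label{sec:hcob}

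For a compact manifold $V$, let $\ch(V)$ be the space of hypersurfaces in $V\times\R$ that agree with $V\times0$ near the boundary and are isotopic to it relative to the boundary. Spaces of collars are contractible, so $\ch(V)$ is a classifying space for the concordance group of $V$. If $V$ is simply connected and $\dim V\ge5$, it classifies bundles of $h$-cobordisms on $V$. We use two theorems.

\begin{itemize}
\item[(H1)] (Igusa \cite{Ig}.) If $\dim V\ge\max(2i+7,3i+4)$, the stabilisation $\ch(V)\to\ch(V\times[0,1])$ is $(i+1)$-connected. Such an $i$ is said to be in the stable range for $V$.
\item[(H2)] (Waldhausen, Jahren, Rognes \cite{WJR}.) For simply connected $V$, the colimit of the stabilisations is naturally equivalent to $\Omega^{\infty+1}\Wh(V)$, where $\Wh$ is the smooth Whitehead spectrum. The functor $\Wh$ preserves $i$-connected maps for $i\ge2$.
\end{itemize}
Put $k=a+c$. For large signature it follows that both maps
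\begin{equation}\label{eq:conn}
\ch(D^{k-2})\longrightarrow\ch(\partial\Delta)\longrightarrow\ch(S^{k-1})
\end{equation}
are $(n+2)$-connected. The first is induced by a disc in $\partial\Delta=S^{a-1}\times S^{c-1}$. The second is stabilisation followed by the inclusion of a tubular neighbourhood of $\partial\Delta$.

Choose a chart $(z,t)\in\R^{k-2}\times\R$ on $S^{k-1}$, centred on $\partial\Delta$, in which $q_{a,c}=t$. Shrinking a hypersurface and inserting it in this chart defines a map $\iota:\ch(D^{k-2})\to\ct_{a,c}$, for any $a,c\ge1$.

\begin{lemma}\label{le:stab}
There are maps $\sigma_\pm:\ch(D^{k-2})\to\ch(D^{k-1})$, with the connectivity stated in (H1), such that $\iota(\cdot)\oplus(\pm s^2)$ is homotopic to $\iota\circ\sigma_\pm$.
\end{lemma}

\begin{proof}
Write a hypersurface as the regular zero set of $f=t+\eps(z,t)$, with $\eps$ compactly supported. Put $t'=t\pm s^2$. The equation $f\pm s^2=0$ reads $t'+\eps(z,t'\mp s^2)=0$. It defines a hypersurface $\sigma_\pm(f)$ in the variables $((z,s),t')$, which equals $\{t'=0\}$ outside a compact set.

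Away from its poles, $S^k$ is parametrised by $(\omega,s)\in S^{k-1}\times\R$, and the zero set of $g\oplus(\pm s^2)$ is $\{g(\omega)\pm s^2=0\}$. For $g=\iota(f)$ this is the insertion of $\sigma_\pm(f)$.

The domain $\{f+s^2\le0\}$ is $\{f\le0\}\times[0,1]$ with rounded corners, so $\sigma_+$ is the usual stabilisation. The map $\sigma_-$ is conjugate to $\sigma_+$ by the reflections $t\mapsto-t$ and $t'\mapsto-t'$.
\end{proof}

We also need the first stable stems at the prime $p$ (see \cite{To,Ra}).

\begin{itemize}
\item[(S)] For $0<i<2m$, the $p$-component of $\pi_i^s$ is given by the image of $J$ when $i\equiv-1\pmod{56}$. It is $\Z/p$, generated by $\beta_1$ and $\alpha_1\beta_1$ respectively, when $i=m$ and $i=m+55$. Otherwise it is zero. The class $\alpha_1$ generates the $p$-component $\Z/p$ of $\pi_{55}^s$ and is detected by the Steenrod operation $\mathcal P^1$.
\end{itemize}

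\begin{lemma}\label{le:kernel}
For large signature, the kernel of $\iota_*:\pi_n\ch(D^{k-2})\to\pi_n\ct_{a,c}$ is finite of order prime to $p$.
\end{lemma}

\begin{proof}
Let $\ce$ be the space of pairs $(D,e)$, where $D$ is a tube and $e:S^{a-1}\to\operatorname{int}D$ is an embedding and a homotopy equivalence. Its base point is $(\Delta,e_0)$, with $e_0$ the core of $\Delta$. By isotopy extension, both forgetful maps on $\ce$ are fibrations.

The base of $(D,e)\mapsto e$ is the space of embeddings $S^{a-1}\to S^{k-1}$, which is $(n+1)$-connected by general position. Its fibre is equivalent to $\ch(\partial\Delta)$: remove from $D$ a thin tubular neighbourhood of $e_0$. With \eqref{eq:conn} this gives $\pi_n\ch(D^{k-2})\cong\pi_n\ce$.

The fibre of $(D,e)\mapsto D$ has $\pi_n=\pi_nG(a)=\pi_n^s$, again by general position. So the kernel of $\iota_*$ is the image of $\pi_n^s\to\pi_n\ce$. Elements of the image of $J$ are represented by families $(\Delta,e_0\circ A)$ with $A\in O(a)$. These lie in the $O(k)$-orbit of $(\Delta,e_0)$. That orbit is the $(c-1)$-connected Stiefel manifold $O(k)/O(c)$, so they vanish in $\pi_n\ce$. By (S), the cokernel of $J$ in degree $n$ has order prime to $p$.
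\end{proof}

\subsection{A particular family of $h$-cobordisms}\label{sec:theta}

In this paragraph spectra are completed at $p$. Let $\CP^\infty_l$ be the stunted projective spectrum with one cell in each even dimension $\ge2l$. We use the following results of Rognes \cite{Ro}, valid for regular primes $p\ge5$.

\begin{itemize}
\item[(R)] The cyclotomic trace gives a cofibre sequence
\[ \mathbf j\vee\Sigma^{-2}ko\longrightarrow\Wh(*)\longrightarrow\Sigma\CP^\infty_{-1}, \]
where $\mathbf j$ is the connective image-of-$J$ spectrum. The first $p$-torsion in $\pi_*\Wh(*)$ is a copy of $\Z/p$ in degree $4p-2$.
\end{itemize}
The rational homotopy of $\Wh(*)$ lies in degrees $\equiv1\pmod4$. So $\pi_{j+1}\Wh(*)=\Z/p$.

\begin{prop}\label{prop:theta}
Every nonzero $\theta\in\pi_{j+1}\Wh(*)$ satisfies $\theta\beta_1\ne0$.
\end{prop}

\begin{proof}
It suffices to find one element with this property. Let $i:S^{58}\to\CP^\infty_{29}$ be the bottom cell, so that $i\alpha_1\in\pi_{113}\CP^\infty_{29}$. The fibre of $\CP^\infty_{-1}\to\CP^\infty_{29}$ has cells in even dimensions from $-2$ to $56$. By (S) its group $\pi_{112}$ vanishes. Hence $i\alpha_1$ lifts to $\pi_{113}\CP^\infty_{-1}$. As $\pi_{113}(\mathbf j\vee\Sigma^{-2}ko)=0$, it lifts further to some $\theta\in\pi_{114}\Wh(*)$. It remains to show that $i\alpha_1\beta_1\neq0$.

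The power maps of $\CP^\infty$ split $\CP^\infty_{29}$ into a wedge, according to the dimension of the cells modulo $56$. The summand $Y$ that contains the bottom cell has one cell in each dimension $58+56t$, $t\ge0$. Consider the exact sequence
\[ \pi_{n+1}(Y/S^{58})\overset{\partial}{\longrightarrow}\pi_n(S^{58})\overset{i_*}{\longrightarrow}\pi_n(Y). \]
The cell of dimension $58+56t$ contributes $\pi^s_{1678-56t}$ to the first group. This degree is $\equiv-2\pmod{56}$, so by (S) only $t=1$ contributes. The first group is thus generated by $\beta_1$ on the $114$-cell.

The attaching map of that cell lies in $\pi^s_{55}$. It vanishes, because $\mathcal P^1u^p=p\,u^{2p-1}=0$ for the generator $u\in H^2(\CP^\infty;\Z/p)$. So $\partial=0$, and $i\alpha_1\beta_1\ne0$.
\end{proof}

\subsection{A particular exotic sphere}\label{sec:sphere}

\begin{prop}\label{prop:sphere}
There are a homotopy $m$-sphere $P$, an embedding $P\times\R^{j-1}\subset\R^{n-1}$ and a smooth map $\phi:P\to\R^N$ such that
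\begin{itemize}
\item[(i)] with its normal framing, $P$ represents $\pm\beta_1\in\pi_m^s$,
\item[(ii)] $\R\,\phi(y)+d\phi(T_yP)=\R^N$ for every $y\in P$.
\end{itemize}
\end{prop}

\begin{proof}
Since $m\equiv6\pmod8$, we have $\pi_mO=\pi_{m-1}O=0$. Thus $\pi_m^s=\pi_m(G/O)$, and an oriented homotopy $m$-sphere has a unique stable framing. By \cite{KM}, the group $\Theta_m$ of homotopy spheres injects into $\pi_m^s$ with index at most $2$. Let $P$ be the element of order $p$ that maps to $\beta_1$.

\emph{The embedding.} By Serre's theorem \cite{Se}, the double suspension $\pi_i(S^{2r-1})\to\pi_{i+2}(S^{2r+1})$ is an isomorphism at $p$ for $i<2rp-3$. So $\beta_1$ desuspends to $S^{59}$, and therefore comes from $\pi_mG(l)$ for $l=j-1=112$.

An element of $\pi_mG(l)$ gives a self-homotopy equivalence of the pair $(S^m\times D^l,S^m\times S^{l-1})$. Its normal invariant is, up to sign, the image of that element in $\pi_m(G/O)$. We can thus choose a self-equivalence with the same normal invariant as $P\times D^l\to S^m\times D^l$. By the $\pi$--$\pi$ theorem \cite[Theorem 3.3]{Wall}, $P\times D^l$ is diffeomorphic to $S^m\times D^l$, which embeds in $\R^{n-1}$. Uniqueness of the stable framing gives (i).

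\emph{The map $\phi$.} We use a theorem of Burghelea and Lashof \cite{BL} (see \cite[Corollary 1.5.2 and \S1.6]{WW}). In the stable range for $D^d$, the Gromoll map
\[ \pi_i\operatorname{Diff}_\partial(D^d)\longrightarrow\Theta_{d+i+1} \]
is onto after inverting $2$. Take $i=N-2=344$ and $d=m-N+1=1277$. The stable range for $D^d$ extends to $424$, and $P$ has odd order, so $P$ is in the image. This means that
\[ P=E\cup(D^N\times S^{d-1}), \]
where $E\to S^{N-1}$ is a $D^d$-bundle with trivialised boundary $S^{N-1}\times S^{d-1}$.

The bundle projection extends to a submersion $\pi:P\setminus(0\times S^{d-1})\to S^{N-1}$, given by $v/|v|$ at $(v,z)\in D^N\times S^{d-1}$. Choose a positive function $\rho$ on its domain that equals $|v|$ near $v=0$, and put $\phi=\rho\,\pi$. Near $v=0$ we have $\phi=v$, which is a submersion. Elsewhere $\phi(y)$ spans the radial direction and $d\phi$ is onto modulo that direction. This proves (ii).
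\end{proof}

We multiply by the last coordinate line to get $P\times\R^j\subset\R^n$, with coordinates $(y,b)$ and $b_j=x_n$. The Pontryagin--Thom map $\beta:S^n\to S^j$, given by $x\mapsto b$, stabilises to $\pm\beta_1$.

\subsection{Construction of the knot}\label{sec:construction}

Since $N-2\ge3j+4$, (H1) and (H2) give $\pi_j\ch(D^{N-2})=\pi_{j+1}\Wh(*)$. Let $\theta$ be an element of order $p$ of this group, and let $q=q_{173,173}$. Represent $\iota_*\theta$ by a family $(g_b)_{b\in\R^j}$ of tube functions on $\R^N$ that is smooth for $w\ne0$ and equals $q$ for $|b|\ge1$. Cutting off $g_b-q$ near $w=0$ gives a smooth family $\hat g_b$, equal to $g_b$ for $|w|\ge1$ and to $q$ for $|b|\ge1$.

The maps $\nabla g_b/|\nabla g_b|$ define an element of $\pi_jG(N)=\pi_j^s$ that is killed by $p$. By (S) it is zero. So there is a smooth homotopy $V_b^s:\R^N\to\R^N$, $s\in[0,1]$, from $\nabla\hat g_b$ to $\nabla q$ that is stationary for $|b|\ge1$. We choose it so that, on $\{|w|\ge1\}$, each $V^s_b$ is homogeneous of degree $1$ and nowhere zero.

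By (ii), $\phi$ is a submersion near its zero set. After multiplying $\phi$ by a large constant, we may therefore assume:
\begin{equation}\label{eq:subm}
\text{if }V_b^s(w)=\phi(y)\text{ and }|w|\le1,\text{ then }d\phi_y\text{ is onto.}
\end{equation}
Define $w_0(y)$ by $\nabla q(w_0(y))=\phi(y)$, and put
\[ f(y,b,w)=\hat g_b(w)-\langle\phi(y),w\rangle+q(w_0(y)). \]
For $|b|\ge1$ this equals $q(w-w_0(y))$. Let $\kappa>0$. Extend the functions $\rho=e^{\kappa b_1}$ and $w_0$ from $P\times\{|b|\le2\}$ to $\R^n$, with $\rho>0$ everywhere and $(\rho,w_0)=(1,0)$ outside a compact set. Define
\[
F(x,w)=\begin{cases}e^{\kappa b_1}f(y,b,w)&\text{if }x=(y,b),\ |b|\le2,\\ \rho(x)\,q(w-w_0(x))&\text{otherwise.}\end{cases}
\]
Thus $F=q(w)$ for $x$ outside a compact set. Its principal part is $\rho(x)g_{b(x)}$, which is homotopic to $g\circ\beta$.

\begin{prop}\label{prop:embedded}
For $\kappa$ large, $F$ generates a knot $K$. Moreover, each restriction $F|_{x_n=t}$ generates an embedded Lagrangian in $T^*\R^{n-1}$.
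\end{prop}

\begin{proof}
Outside $P\times\{|b|<1\}$ the function $F$ generates the zero section. Over $P\times\{|b|\le2\}$ its fibre-critical equation is $V^0_b(w)=\phi(y)$.

\emph{Regularity.} For fixed $s$ and $b$, the equation $V_b^s(w)=\phi(y)$ is regular in $(y,w)$. If $|w|\le1$ this follows from \eqref{eq:subm}. If $|w|>1$, then $dV_b^s(w)\,w=V^s_b(w)=\phi(y)$ by homogeneity, and (ii) applies. Hence $F$ and its restrictions to $\{x_n=t\}$ have regular fibre-critical equations.

The solution sets are compact and form a bundle over the parameters $(s,b)$. Transport from $s=0$ to $s=1$ identifies the critical locus of $F$ with the graph of $w_0$, hence with $\R^n$, by a map that is standard outside a compact set.

\emph{Injectivity.} Let $Z$ be the set of $(y,b,w,w')$ such that $|b|\le1$, $w\ne w'$, both $w$ and $w'$ are fibre-critical, and the momenta $\partial_yf$ at these two points agree. For each $b$, the function $f(\cdot,b,\cdot)$ defines a Lagrangian immersion into $T^*P$. So $Z$ stays away from the diagonal $w=w'$, and is compact.

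At a point of $Z$, the nonzero vector $w-w'$ is orthogonal to the image of $d\phi_y$. By \eqref{eq:subm} we get $|w|,|w'|>1$, and by (ii) we get $\langle\phi(y),w-w'\rangle\ne0$. Euler's identity gives $2\hat g_b(w)=\langle\phi(y),w\rangle$, and likewise for $w'$. Therefore
\[ f(y,b,w)-f(y,b,w')=-\tfrac12\langle\phi(y),w-w'\rangle\ne0\qquad\text{on }Z. \]
Now $\partial_{b_1}F=e^{\kappa b_1}(\kappa f+\partial_{b_1}f)$. Since $Z$ is compact, for large $\kappa$ this momentum takes different values at $w$ and $w'$, everywhere on $Z$.

So distinct critical points over the same base point are separated by their momenta in the directions $y$ and $b_1$. These directions are tangent to $\{x_n=t\}$, and both claims follow.
\end{proof}

\subsection{Proof of theorem \ref{thm:knot}}\label{sec:proofknot}

\noindent\textbf{Step 1: the inverse.} Write $x=(z,t)$ with $t=x_n$, and choose $R$ with $F=q$ for $|t|\ge R$. Let $\vartheta:\R\to\R$ be smooth and even, with $\vartheta(t)=|t|-2R$ for $|t|\ge R$ and $-2R\le\vartheta\le-R$ on $[-R,R]$.

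By the second claim of proposition \ref{prop:embedded}, the functions $F(z,\vartheta(t)+s,w)$, $0\le s\le3R$, generate embedded Lagrangians. These form a compactly supported isotopy. For $s=0$ we get $\bar K\#K$, and for $s=3R$ we get $\R^n$. This proves a).

\medskip\noindent\textbf{Step 2: the obstruction.} Let $Q=S^n$ or $\T^n$. Rescale $F$ into a chart and extend it by $q$. We obtain a tame function, still written $F$, that generates $Q\#K$. Its class is $\tau=[g\circ\beta\circ\nu]$. We claim that \emph{neither $\tau$ nor $2\tau$ is rigid}.

Note first that $2\tau=[g\circ(2\beta)\circ\nu]$. Indeed, for a based map $\gamma:S^n\to\ct_{173,173}$ we have $[\gamma\oplus\gamma]=[\gamma\oplus q]+[q\oplus\gamma]$ in $\pi_n$. The rotations that mix the two copies of $\R^N$ preserve $q\oplus q$, and they show that the two summands are equal.

Suppose that $l\tau$ is rigid, with $l=1$ or $2$. By lemma \ref{le:torus}, $(g\oplus q')\circ(l\beta)$ is null-homotopic for some constant form $q'$. We may enlarge $q'$ so that the total signature $(a,c)$ is large. By lemma \ref{le:stab}, $g\oplus q'$ represents $\iota_*\theta'$, where $\theta'\in\pi_j\ch(D^{a+c-2})$ again has order $p$.

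In degrees up to $n$, the space $\ch(D^{a+c-2})$ is equivalent to the infinite loop space $\Omega^{\infty+1}\Wh(*)$. Composition with $\beta$ is therefore multiplication by its stable class, so $\theta'\circ(l\beta)=\pm l\,\theta'\beta_1$. This element has order $p$ by proposition \ref{prop:theta}, and it lies in the kernel of $\iota_*$. This contradicts lemma \ref{le:kernel} and proves the claim.

\medskip\noindent\textbf{Step 3: conclusion.} We use the following remark. If a tame function over $Q\times\T^k$ generates a product $\Lambda\times\T^k$, its critical locus submerses onto $\T^k$. Its restriction over $Q\times0$ is then a tame function that generates $\Lambda$.

Suppose that b) fails. By proposition \ref{prop:gf}.a) and the remark, the zero section of $T^*Q$ has a tame generating function of class $\tau$. By proposition \ref{prop:gf}.b), $\tau$ is rigid, contrary to step 2.

Suppose that c) fails, and place $K$ and $\bar K$ over disjoint balls of $\T^n$. In the same way, $\T^n\#\bar K$ is generated by a tame function $F'$ of class $\tau$. Near each point of $\T^n$, one of $F$ and $F'$ generates the zero section. Hence $F(x,w)+F'(x,w')$ is a tame function of class $2\tau$ that generates $\T^n\#K\#\bar K$. By a), this Lagrangian is Hamiltonian isotopic to the zero section. Proposition \ref{prop:gf} shows that $2\tau$ is rigid, contrary to step 2. \qed

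\section{$\cc^0$-flexibility and rigidity of Lagrangians}\label{sec:c0}

\subsection{Proof of theorem \ref{thm:main}}

We have to exclude all symplectic diffeomorphisms, and not only the Hamiltonian ones. For this we use a compact version of Polterovich's tori in the cotangent bundle of the Klein bottle (see \cite{ACLS}).

Let $d=n+k$. On $\R^{2n}/\Z^{2n}$ consider the map $\sigma$ given by
\[ x_1\mapsto x_1+\tfrac12,\qquad (x_n,\xi_n)\mapsto(-x_n,-\xi_n), \]
the other coordinates being fixed. It is a free involution that preserves the flat K\"ahler structure. Let $M_0$ be the quotient. Put $v=(0,\dots,0,\frac14)$. The torus $\{\xi=v\}$ is disjoint from its image $\{\xi=-v\}$, so it projects to an embedded Lagrangian torus $L_0\subset M_0$.

Apply proposition \ref{prop:swindle} to $K$ and $\bar K$, and rescale the result into a small flat ball centred on $L_0$. We get a homeomorphism $h_0$ of $M_0$ such that $h_0(L_0)$ is the smooth Lagrangian torus $L_0\#K$. Put
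\[ M=M_0\times\T^{2k},\qquad L=L_0\times\T^k,\qquad h=h_0\times\mathrm{id},\qquad L'=h(L), \]
where $\T^k\subset\T^{2k}$ is the standard Lagrangian torus. All assertions other than b) are clear.

Suppose that a symplectic diffeomorphism $f$ takes $L$ to $L'$. The groups $\pi_1L$ and $\pi_1L'$ have the same image in $\pi_1M$, namely the normal subgroup of integer translations in the $x$-variables. So $f$ preserves this subgroup. It lifts to a symplectic diffeomorphism $\tilde f$ of the corresponding cover, which is $T^*\T^d$.

The components of the preimage of $L$ are translates of the zero section by constant $1$-forms. Any two of them are Lagrangian isotopic. Applying $\tilde f$, the same holds for the components of the preimage of $L'$. Among these are a translate of $\Lambda_0=(\T^n\#K)\times\T^k$ and its image under $\sigma$, which is a translate of $\Lambda_1=(\T^n\#\bar K)\times\T^k$.

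We thus have a Lagrangian isotopy between translates of $\Lambda_0$ and $\Lambda_1$. Its members are homotopy equivalent to $T^*\T^d$ by inclusion. So each of them has a unique exact translate by a constant $1$-form, and this translate depends smoothly on the parameter. We obtain an exact isotopy from $\Lambda_0$ to $\Lambda_1$, hence a Hamiltonian one. This contradicts theorem \ref{thm:knot}.c). \qed

\subsection{Proof of theorem \ref{thm:cotangent}}

We combine the estimate of \cite{MO} with a telescope argument, of the kind used for Liouville manifolds in \cite[\S11.2]{CE}. Let $W_t\subset T^*L$ and $W'_t\subset T^*L'$ be the closed disc bundles of radius $t$. For small $t$ we regard them as Weinstein neighbourhoods. Rescaling the metrics, we may assume that $h(W_1)$ lies in a Weinstein neighbourhood of $L'$ and that, for some $r\in(0,1)$,
\[ h(W_r)\subset\operatorname{int}W'_1,\qquad W'_1\subset\operatorname{int}h(W_1). \]
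The same inclusions hold, with a uniform margin, for symplectic diffeomorphisms $f_l$ close enough to $h$.

The embeddings $f_l|_L:L\to T^*L'$ are homotopic to $h|_L$. Their Liouville classes tend to $0$ as $f_l\to h$, by \cite[Theorem 3.a) and the proof of Theorem 1]{MO}. Compose one $f_l$ with the translation by a small closed $1$-form. This gives an \emph{exact} symplectic embedding $i:W_1\to T^*L'$ that satisfies the same inclusions. Conjugating by fibrewise dilations gives exact embeddings $i_t:W_t\to T^*L'$, $t\ge1$, with
\[ i_t(W_{rt})\subset\operatorname{int}W'_t,\qquad W'_t\subset i_t(W_t). \]

We construct $t_l\to\infty$ and Hamiltonian diffeomorphisms $\psi_l$ supported in $W'_{t_l}$, such that each map $\psi_l\circ i_{t_l}$ extends the previous one. Start with $t_0=1$ and $\psi_0=\mathrm{id}$. Given $t_l$, we have $i_t(W_{t_l})\subset\operatorname{int}W'_t$ for $t\ge t_l/r$. So for $t_{l+1}$ large, the exact isotopy $i_t|_{W_{t_l}}$, $t_l\le t\le t_{l+1}$, stays in the interior of $W'_{t_{l+1}}$. It extends to a Hamiltonian isotopy supported there. This yields $\chi$ with $\chi\circ i_{t_{l+1}}=i_{t_l}$ on $W_{t_l}$, and we put $\psi_{l+1}=\psi_l\circ\chi$.

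The maps $\psi_l\circ i_{t_l}$ define a symplectic embedding $T^*L\to T^*L'$. Its image contains $\psi_l(W'_{t_l})=W'_{t_l}$ for every $l$, so it is onto. \qed

\section{Nearby Lagrangians}\label{sec:nlc}

\begin{proof}[Proof of corollary \ref{cor:conj}]
Let $\Lambda$ be $S^n\#K\subset T^*S^n$ or $(\T^n\#K)\times\T^k\subset T^*\T^{n+k}$, and let $Q$ denote the zero section. The Lagrangian $\Lambda$ is exact, since $K$ is simply connected and the complement of a ball in $\R^n$ is connected. By theorem \ref{thm:knot}.b), it is not Hamiltonian isotopic to $Q$.

Fix a Weinstein neighbourhood $\mathcal W$ of $\Lambda$. Proposition \ref{prop:swindle} provides a homeomorphism that takes $Q$ to $\Lambda$ and is a uniform limit of Hamiltonian diffeomorphisms. So some Hamiltonian diffeomorphism $f$ satisfies $f(Q)\subset\mathcal W$. The exact Lagrangian $f^{-1}(\Lambda)$ has the Weinstein neighbourhood $f^{-1}(\mathcal W)$, which contains $Q$. Yet it is not Hamiltonian isotopic to $Q$.
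\end{proof}

\appendix
\section{Tame generating functions}

We prove proposition \ref{prop:gf}. Part a) is the composition formula of Chaperon, Laudenbach and Sikorav \cite{LS85}, with a cut-off. Part b) follows the Morse-theoretic argument of \cite{Kr,OAI}.

\subsection{Persistence}

It suffices to treat $\psi(\Lambda)$, where $\psi$ is a compactly supported Hamiltonian diffeomorphism that is $\cc^1$-close to the identity. Embed $Q$ in some $\R^D$, give it the induced metric, and let $\pi_x:\R^D\to T_xQ\cong T_x^*Q$ be the orthogonal projection.

For $(x,\xi)=\psi(x',\xi')$, write $x'=\exp_xu$ with $u$ small, and put $\eta=(d_u\exp_x)^*\xi'\in T_x^*Q$. The map $(x',\xi')\mapsto(x,\eta)$ is compactly supported and $\cc^1$-close to the identity, so it is a diffeomorphism of $T^*Q$. Let $A$ be the compactly supported primitive of $\psi^*\lambda-\lambda$, and define the compactly supported function $S(x,\eta)=A+\langle\eta,u\rangle$. In a local trivialisation, $\xi'dx'=(\xi'\cdot\partial_x\exp)\,dx+\eta\,du$. Therefore
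\[ \partial_\eta S=u,\qquad \partial_xS=\xi-\xi'\cdot\partial_x\exp. \]

Now take $u,\eta\in\R^D$ as new fibre variables, and consider
\[ F_1(x,w,u,\eta)=F(\exp_x(\pi_xu),w)-\langle\eta,u\rangle+S(x,\pi_x\eta). \]
Its fibre-critical equations say that $u$ and $\eta$ are tangent to $Q$, that $u=\partial_\eta S$, and that
\[ \xi'=\partial_xF(x',w),\qquad\nabla_wF(x',w)=0. \]
Here $(x',\xi')$ is the point that corresponds to $(x,\eta)$. This system is regular because that of $F$ is, and at a solution $\partial_xF_1=\xi$. So $F_1$ generates $\psi(\Lambda)$.

To make it tame, choose $T,c>0$ with $|\nabla_wF|\ge c|w|$ for $|w|\ge T$, and let $\delta=\max|\partial_\eta S|$. Choose compactly supported cut-off functions $\chi_1(u)$ and $\chi_2(w)$, equal to $1$ near $\{|u|\le\delta\}$ and $\{|w|\le T\}$ respectively. A logarithmic cut-off achieves $|\nabla\chi_2|\le\eps/|w|$ for any given $\eps>0$. Let $F'$ be obtained from $F_1$ by replacing $\pi_xu$ with $\chi_1(u)\chi_2(w)\pi_xu$ in the first term.

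At a fibre-critical point of $F'$ we still have $|u|\le\delta$. For such $u$ and for $|w|\ge T$, the bound on $\partial_xF$ gives
\[ |\nabla_wF'|\ge c|w|-C'\eps|w|, \]
with $C'$ independent of $\eps$. For small $\eps$, the functions $F'$ and $F_1$ thus have the same fibre-critical points and agree near them.

Finally, $F'-F(x,w)+\langle\eta,u\rangle$ is the sum of $S(x,\pi_x\eta)$ and a compactly supported function of $(x,w,u)$. So $F'$ is tame, with principal part $g_x(w)-\langle\eta,u\rangle$. This proves a).

\subsection{Functions with one critical point}

Assume that $F$ generates the zero section. Then each $F_x$ has exactly one critical point, and it is nondegenerate. Let $E$ be the bundle of negative eigenspaces of the Hessians. Add to $F$ a family $q_{E'}$ with $E'=-E$ in $\KO(Q)$, and then a constant form. This changes $[F]$ by $-r(E)$. It allows us to assume that the Hessians have large signature $(a,c)$ and trivial negative and positive eigenbundles. We must then show that the principal part $g$ is null-homotopic. Put $k=a+c$, and let $B\subset\R^k$ be the closed unit ball.

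\medskip\noindent\textbf{A handle decomposition.} Fix $\eps>0$ such that no $g_x|_{\partial B}$ has a critical value in $[-2\eps,2\eps]$. Replace $F$ by $R^{-2}F(x,Rw)$ with $R$ large. Then $F_x$ is $\cc^1$-close to $g_x$ on $B$, uniformly in $x$. The set
\[ X_x=B\cap\{|F_x|\le\eps\} \]
contains the critical point. It is a cobordism with bottom $X_x^-=B\cap\{F_x=-\eps\}$, and $F_x$ has no critical point on its side face $X_x\cap\partial B$.

By Euler's identity for $g_x$, the radial vector field points outwards along all faces of $X_x$. So $X_x$ is a star-shaped disc with corners. Radial projection identifies $X_x^-$ with
\[ D_x=\partial B\cap\{F_x\le-\eps\}. \]
The family $(D_x)$ is isotopic to the family of tubes of $g$.

Choose fibrewise Morse charts with the constant model $q_{a,c}$, and gradient-like vector fields tangent to the side faces. They present $X_x$ as $X_x^-\times[0,1]$ with one $a$-handle, attached along a smooth family of embeddings $e_x:S^{a-1}\times D^c\to\operatorname{int}X^-_x$. Since $X_x$ is contractible and $X_x^-$ is simply connected, $e_x$ is a homotopy equivalence. The closure $W_x$ of the complement of its image is thus an $h$-cobordism on $S^{a-1}\times S^{c-1}=\partial\Delta$. We obtain a map $W:Q\to\ch(\partial\Delta)$.

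\medskip\noindent\textbf{The map $W$ is null-homotopic.} Consider the flow lines that meet the image of $e_x$, together with the ascending disc. They form a copy of a fixed model disc $X'$, and
\[ X_x=X'\cup(W_x\times[0,1]), \]
glued along $\partial\Delta\times[0,1]\subset\partial X'$. Round the corners and push $X'$ into the interior of $X_x$. Its complement is then the bundle of $h$-cobordisms on $\partial X'\cong S^{k-1}$ obtained from $W$ by the second map of \eqref{eq:conn}.

On the other hand, the $X_x$ form a trivial disc bundle. Any family of embeddings of a disc into a disc of the same dimension can be shrunk to a family of round ones, whose complements are products. So the image of $W$ in $\ch(S^{k-1})$ is null-homotopic. By the connectivity of \eqref{eq:conn}, $W$ itself is null-homotopic.

It follows that $(D_x)$ is a family of tubular neighbourhoods of a family of embeddings $S^{a-1}\to S^{k-1}$. The space of these embeddings is $n$-connected, and tubular neighbourhoods are unique up to contractible choice. So $(D_x)$ is homotopic to a constant family, and so is $g$. This proves b). \qed

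\end{document}
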